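\documentclass{siamltex}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Twinkling Exponents of Waves Focused by a Random Phase Screen in the Short-Wavelength Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A wave that has crossed a smooth random medium concentrates on caustics, and the moments of its intensity grow like powers of the wavenumber. What are these powers? In 1977 Berry predicted them from the classification of catastrophes, for all moments in one transverse dimension and up to the thirteenth moment in two. Here we determine all of them, with proofs, for a Gaussian phase screen in one and two transverse dimensions. The answer is a closed formula that needs no classification. It confirms the two-dimensional prediction up to the eleventh moment and corrects the twelfth and the thirteenth. In higher dimensions we prove the formula for all sufficiently high moments. The same estimates give the convergence exponent of the singular integral in Tarry's problem, in every dimension, for all sufficiently large degrees.
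\end{abstract}

\section{Introduction}

Light refracted by rippling water or by a layer of irregular air does not form a speckle pattern at once. It first focuses on random caustics, which are responsible for the bright lines on the floor of a pool and for strong twinkling \cite{berryupstill}. The mean intensity remains bounded as the wavenumber $k$ increases, but the higher moments diverge. The second moment grows logarithmically \cite{jakeman}. Berry \cite{berry} argued that the $n$th moment grows like $k^{\nu_n}$, with universal \emph{twinkling exponents} $\nu_n$. In his argument each type of catastrophe contributes a power of $k$, obtained by weighing its brightness against its rarity, and the largest power wins. This gives a formula for all $n$ in one transverse dimension, where asymptotic calculations for a random screen were later made by Hannay \cite{hannay}. In two transverse dimensions, which is the case of optics, it gives a table that stops at $n=13$. The first exponents were measured in \cite{walker}.

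This theory leaves two questions open:

- are the predicted exponents the true ones? An average over the medium involves all degenerate critical points of the phase, including families with continuous moduli and the transitions between types. We know of no proof that controls them all. We will show that the one-dimensional prediction is correct, that the two-dimensional one is correct for $n\le 11$, and that the values for $n=12,13$ are too small.

- what are the two-dimensional exponents for $n>13$? No finite list of catastrophes can answer this. We will obtain a formula valid for every $n$.

We settle both questions for a plane wave crossing a smooth Gaussian phase screen. Rigorous work on high-order moments has mostly concerned the scintillation regime, in which the medium is weak and the distance is long. Garnier and S{\o}lna \cite{gs16} proved the Gaussian summation rule for the fourth moment in that regime, and Bal and Nair \cite{balnair} treated all orders. Our starting point is the analysis of time reversal in \cite{gs17}, from which we take two ideas. The first is that a moment is governed by a generalized potential, which selects the configurations where each field is paired with a conjugate field. The second is the memory effect: a linear phase imposed in one plane displaces the pattern observed in another. In the focusing regime the memory effect allows us to isolate a small part of the screen. The generalized potential then reduces the moment to the volume of a neighborhood of the pairings. This volume is dominated by the places where different pairings meet, and the twinkling exponents measure their weight.

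For the upper bound we use the stationary set inequality of Basu, Guo, Zhang, and Zorin-Kranich \cite{bgzz}. As in their solution of the two-dimensional Tarry problem, we then count the polynomials that are nearly constant on a large set. Our count combines the two-ends reduction of Wolff \cite{wolff} with an interpolation estimate that is uniform in the terms of higher degree. This estimate is the main new step, and it also works in higher dimensions when the degree is large.

Section \ref{sec:model} introduces the model and the two ideas above. The main result is Proposition \ref{prop:main} in Section \ref{sec:regime}. The lower bound is proved in Section \ref{sec:lower}, and the upper bound in Sections \ref{sec:stat} and \ref{sec:upper}. Section \ref{sec:tarry} contains the application to Tarry's problem.

\section{Phase-Screen Experiment}
\label{sec:model}

The transverse variable belongs to $\RR^d$. A plane wave with wavenumber $k\ge 2$ acquires the phase $k\varphi(y)$ at the screen and then propagates freely over a fixed distance $L>0$. We assume that $\varphi$ is a real, centered, stationary Gaussian field with covariance
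$$
C(y)=\int e^{i\xi\cdot y}\hat C(\xi)\,d\xi ,\qquad \hat C\ge0,\qquad
0<\int |\xi|^j\hat C(\xi)\,d\xi<\infty\quad\mbox{for all }j\ge0 .
$$
Then $\varphi$ is smooth, and the supremum of any of its derivatives over a unit ball has moments of all orders. Moreover its Taylor polynomial of any degree is a nondegenerate Gaussian vector, since the variance of $\sum b_\alpha\partial^\alpha\varphi(0)$ is $\int|\sum b_\alpha(i\xi)^\alpha|^2\hat C(\xi)d\xi>0$ for $b\ne0$.

We write $\|\cdot\|_q$ for the norm in $L^q(\PP)$, and $|E|$ for the Lebesgue measure of a set $E$. The space $\cP_m$ of real polynomials of degree at most $m$ carries the Lebesgue measure of the coefficients. The notation $\lesssim$ hides constants that may depend on the dimension, the degrees, the order of the moment, $C$, $L$, and auxiliary exponents such as $\eps$, but never on $k$ or on a length scale that is being varied. A dyadic number is an integer power of $2$.

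\subsection{The Transmitted Field}
In the paraxial approximation the field at distance $L$ is
\begin{equation}
\label{eq:u}
u_k(x)=\Big(\frac{k}{2\pi iL}\Big)^{d/2}\int\exp\Big(ik\varphi(y)+\frac{ik|y-x|^2}{2L}\Big)dy .
\end{equation}
For a smooth function $\psi$ with bounded derivatives we set
$$
J_k(\psi)=\int\psi(y)e^{ik\Phi(y)}dy,\qquad \Phi(y)=\varphi(y)+\frac{|y|^2}{2L}.
$$
To define this integral, split it into unit cells with a smooth partition of unity. Consider a cell at a large distance $r$ from the origin. Except on an event whose probability decays faster than any power of $r$, the derivatives of $\varphi$ up to any given order are at most $r^{1/2}$ on the cell. Then $|\nabla\Phi|\gtrsim r$, and each integration by parts gains a factor $(kr)^{-1}$. Hence, for all $q$ and $B$,
\begin{equation}
\label{eq:tail}
\big\|\mbox{contribution of a cell at distance }r\big\|_q\lesssim(1+r)^{-B},
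\end{equation}
with a constant that involves finitely many derivatives of $\psi$. So the sum over the cells converges in every $L^q(\PP)$, and it is the limit of the integrals with a smooth cut-off of increasing radius and any fixed center. It follows that $u_k$ is stationary and that
\begin{equation}
\label{eq:uJ}
\EE\big[|u_k(x)|^{2n}\big]=\Big(\frac{k}{2\pi L}\Big)^{nd}\EE\big[|J_k(1)|^{2n}\big].
\end{equation}

\subsection{The Moments and the Generalized Potential}
Let $\psi$ be real and compactly supported, and write $Y=(y_1,\dots,y_n)$, $Y'=(y_1',\dots,y_n')$. Averaging over the screen gives
$$
\EE\big[|J_k(\psi)|^{2n}\big]=\iint\prod_{j}\psi(y_j)\psi(y_j')
\exp\Big(\frac{ik}{2L}\sum_j(|y_j|^2-|y_j'|^2)+k^2U_n\Big)dYdY',
$$
where
$$
U_n=\sum_{j,l}C(y_j-y_l')-\sum_{j<l}\big[C(y_j-y_l)+C(y_j'-y_l')\big]-nC(0).
$$
For $n=2$ this is the generalized potential of \cite{gs17}. It equals $-\frac12{\rm Var}\sum_j(\varphi(y_j)-\varphi(y_j'))$, so it is nonpositive, and it vanishes on the $n!$ pairings, where $Y'$ is a permutation of $Y$.

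We will use this formula for polynomial phases. If the coefficients of $P\in\cP_M$ form a Gaussian vector with mean $b$ and covariance $\Gamma$, then
\begin{equation}
\label{eq:mom}
\EE\Big[\Big|\int\psi e^{iP}dy\Big|^{2n}\Big]=\iint\prod_{j}\psi(y_j)\psi(y_j')
\exp\Big(ib\cdot p-\frac12p\cdot\Gamma p\Big)dYdY',
\end{equation}
where $p=(p_\alpha)_{|\alpha|\le M}$ measures the defect of pairing:
$$
p_\alpha(Y,Y')=\sum_{j=1}^n\big(y_j^\alpha-(y_j')^\alpha\big).
$$

\subsection{The Memory Effect}
A linear phase on the screen moves the observation point. Indeed, completing the square shows that
$$
J_k(e^{i\xi\cdot y})=\Big(\frac{2\pi iL}{k}\Big)^{d/2}e^{-iL|\xi|^2/(2k)}u_k\Big(-\frac{L\xi}{k}\Big).
$$
By stationarity its $L^q(\PP)$ norm is that of $J_k(1)$. Now expand $\psi\in C_c^\infty(\RR^d)$ as $(2\pi)^{-d}\int\hat\psi(\xi)e^{i\xi\cdot y}d\xi$. Minkowski's inequality gives
\begin{equation}
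\label{eq:memory}
\|J_k(\psi)\|_q\le(2\pi)^{-d}\|\hat\psi\|_{L^1}\|J_k(1)\|_q .
\end{equation}
To justify the exchange of integrals, insert a cut-off of radius $R$. By stationarity and (\ref{eq:tail}), the truncated integrals are bounded in $L^q(\PP)$ uniformly in $R$ and $\xi$, so we can let $R\to\infty$.

The norm $\|\hat\psi\|_{L^1}$ is invariant under dilation. Thus the moments of the full field control those of an arbitrarily small aperture.

\section{The Focusing Regime}
\label{sec:regime}

We now let $k\to\infty$ with $\varphi$ and $L$ fixed. The exponents are expressed in terms of
$$
N_m=\dim\cP_m=\binom{m+d}{d},\qquad
S_m=\sum_{|\alpha|\le m}\alpha_1=\binom{m+d}{d+1}=\frac{mN_m}{d+1},
$$
and of the concave function
$$
\gamma(s)=\min_{m\in\{1,2,\dots\}}\frac1m\Big(s+\frac{S_m}{d}\Big).
$$
Since $mS_{m+1}=(m+d+1)S_m$, the lines with indices $m$ and $m+1$ cross at $s=S_m$. Therefore
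\begin{equation}
\label{eq:slope}
\gamma(S_m)=\frac{N_m}{d},\qquad \gamma'=\frac1m\ \mbox{ on }(S_{m-1},S_m).
\end{equation}
For real $q$ we define
\begin{equation}
\label{eq:kappa}
q_j=q-d-2+2j\quad(1\le j\le d),\qquad \kappa(q)=\sum_{j=1}^d\gamma(q_j)-1 .
\end{equation}
The choice $m=2$ in the minimum shows that $\kappa(q)\le dq/2$.

\begin{proposition}
\label{prop:main}
Let $d=1$ or $d=2$. For every integer $n\ge2$, every $L>0$, and every $x$,
\begin{equation}
\label{eq:main}
\lim_{k\to\infty}\frac{\log\EE\big[|u_k(x)|^{2n}\big]}{\log k}=\nu_n:=nd-\kappa(2n).
\end{equation}
For each $d\ge3$ there is an integer $n_0(d)$ such that (\ref{eq:main}) holds for $n\ge n_0(d)$.
\end{proposition}

For $d=1$ the exponent is
$$
\nu_n=n-\min_{m}\Big(\frac{2n-1}{m}+\frac{m-1}{2}\Big),
$$
as predicted in \cite{berry}. For $d=2$ it is
$$
\nu_n=2n+1-\gamma(2n-2)-\gamma(2n),\qquad
\gamma(s)=\min_m\Big(\frac sm+\frac{(m+1)(m+2)}{12}\Big),
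$$
so that $\nu_n=2n-\frac12(12n)^{2/3}+O(n^{1/3})$. The first values are
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccccccccccc}
n&2&3&4&5&6&7&8&9&10&11&12&13&14\\ \hline
d=1&0&\frac13&\frac34&\frac54&\frac95&\frac{12}5&3&\frac{11}3&\frac{13}3&5&\frac{40}7&\frac{45}7&\frac{50}7\\
d=2&0&\frac13&1&\frac53&\frac52&\frac72&\frac92&\frac{11}2&\frac{13}2&\frac{38}5&\frac{44}5&10&\frac{56}5
\end{array}
$$
The last row agrees with Berry's table \cite{berry,berryupstill} for $n\le11$. The last two entries of that table are $87/10$ and $157/16$, which are the contributions of the singularities $y_1^4+y_2^5$ and $y_1^4+y_1y_2^4$. The proof of the lower bound shows that these are outweighed by patches of the screen of size $k^{-1/5}\times k^{-1/5}$, that is, by critical points where the expansion of the phase starts at degree five.

We deduce Proposition \ref{prop:main} from two statements on polynomial phases. In both of them
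$$
P=k(g+h),
$$
where $g\in\cP_M$ has a fixed centered nondegenerate Gaussian law and $h\in\cP_M$ is deterministic.

\begin{proposition}
\label{prop:lower}
Let $n\ge d$ and fix $h$. Let $\psi_0\in C_c^\infty(\RR^d)$ be nonnegative and at least $1$ on the unit ball. If $\rho=k^{-\eps}$, with $\eps>0$ small enough in terms of $n$ and $d$, then for large $k$
$$
\EE\Big[\Big|\int\psi_0(y/\rho)e^{iP(y)}dy\Big|^{2n}\Big]\gtrsim\rho^dk^{-\kappa(2n)}.
$$
\end{proposition}

\begin{proposition}
\label{prop:upper}
Let $d$ and $n$ be as in Proposition \ref{prop:main}, and let $M$ be large enough in terms of $n$ and $d$. For every $\eps>0$, uniformly in $h$ and in $0<\rho\le1$,
$$
\EE\Big[\Big|\int_{[0,\rho]^d}e^{iP(y)}dy\Big|^{2n}\Big]\lesssim k^{-\kappa(2n)+\eps}.
$$
\end{proposition}

{\it Proof of Proposition \ref{prop:main}.}
Let $q=2n$ and fix a small $\eps>0$. Choose $M$ large, with $\eps(M+1)\ge d+1$. On a set of diameter $O(k^{-\eps})$ we can replace $\varphi$ by its Taylor polynomial $g$ of degree $M$. This changes $e^{ik\Phi}$ by $O(k^{-d})$ in $L^q(\PP)$, which is negligible because $\kappa(q)/q\le d/2$.

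For the lower bound, apply (\ref{eq:memory}) to $\psi=\psi_0(k^\eps\,\cdot)$. Then apply Proposition \ref{prop:lower} with $h=|y|^2/(2L)$. This gives $\|J_k(1)\|_q^q\gtrsim k^{-\kappa(q)-d\eps}$.

For the upper bound, let $\chi$ be smooth, equal to $1$ on $[-1,1]^d$, and supported in $[-2,2]^d$. By (\ref{eq:tail}) we can replace $J_k(1)$ by $J_k(\chi(k^{-\eps}\cdot))$, with an error smaller than any power of $k$. Expanding the cut-off in plane waves gives
$$
\|J_k(\chi(k^{-\eps}\cdot))\|_q\lesssim\sup_\xi\Big\|\int_{[-2k^\eps,2k^\eps]^d}e^{ik\Phi(y)+i\xi\cdot y}dy\Big\|_q .
$$
Divide the domain into $O(k^{2d\eps})$ cubes with side comparable to $k^{-\eps}$. In each cube take the Taylor expansion at a corner. The law of $g$ does not depend on the cube, and the deterministic part of the phase goes into $h$. Proposition \ref{prop:upper} gives $\|J_k(1)\|_q^q\lesssim k^{-\kappa(q)+\eps+2dq\eps}$. As $\eps$ is arbitrary, (\ref{eq:uJ}) completes the proof. \hfill$\Box$

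\section{Contribution of the Colliding Pairings}
\label{sec:lower}

In this section we prove Proposition \ref{prop:lower}. Let $q=2n$.

The density of $g+h$ is bounded below by a constant times the density of a centered Gaussian vector with covariance $s^2I$, if $s>0$ is small. For this last law the integrand in (\ref{eq:mom}) is nonnegative. Hence, for any fixed $K_0$, the moment is $\gtrsim|{\cal E}|$, where
$$
{\cal E}=\big\{(Y,Y'):\ |y_j|,|y_j'|\le\rho\mbox{ for all }j,\quad |p(Y,Y')|\le K_0/k\big\}.
$$
We bound $|{\cal E}|$ from below by placing all $2n$ points in one small box.

Choose $m\ge2$ with $S_{m-1}\le q_1\le S_m$. Since $S_{m+1}-S_m=N_m\ge2d$, we have $q_d\le S_{m+1}$. Set $w_j=1/m$ if $q_j\le S_m$, and $w_j=1/(m+1)$ otherwise. By (\ref{eq:slope}),
\begin{equation}
\label{eq:kw}
\kappa(q)=N_m-1+\sum_j(q_j-S_m)w_j .
\end{equation}
Let $a_j=k^{-w_j}$ and $D_a={\rm diag}(a_1,\dots,a_d)$. Then $ka^\alpha\ge1$ for $|\alpha|\le m$, and $ka^\alpha\le1$ for $|\alpha|>m$. We assume that $\eps<1/(m+1)$, so that all $a_j$ are much smaller than $\rho$.

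Let $Q=[-\frac12,\frac12]^d$, and let $\be_1,\dots,\be_d$ be the coordinate vectors. Let ${\cal D}$ be the set of $Z\in Q^n$ for which $z_l-z_1$ is within a small fixed distance of $\be_l/2$, for $2\le l\le d$. It has positive measure. Sort the elements of ${\cal D}$ according to the values of $\sum_jz_j^\alpha$, $1\le|\alpha|\le m$, using intervals of length $(ka^\alpha)^{-1}$. There are $O(\prod ka^\alpha)$ classes. By the Cauchy--Schwarz inequality, the set ${\cal Z}$ of pairs $(Z,Z')$ that lie in a common class satisfies
\begin{equation}
\label{eq:Z}
|{\cal Z}|\gtrsim\prod_{1\le|\alpha|\le m}(ka^\alpha)^{-1}=k^{1-N_m}\prod_ja_j^{-S_m}.
\end{equation}
On ${\cal Z}$ we have $|a^\alpha p_\alpha(Z,Z')|\le2n/k$ for every $\alpha$.

Let $|v|\le\rho/2$, and let $U$ be an upper triangular matrix with unit diagonal and entries in $[-1,1]$. Apply the map $z\mapsto y=v+UD_az$ to all $2n$ points. Each $y^\beta$ is a combination, with bounded coefficients, of the $a^\alpha z^\alpha$. So ${\cal Z}$ is mapped into ${\cal E}$ if $K_0$ is large, and its image has measure $|{\cal Z}|\prod_ja_j^q$.

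It remains to control the overlap of these images. Suppose that $(Y,Y')$ belongs to one of them, and put $T=U^{-1}$. The $i$th row of $T$ satisfies
$$
(y_l-y_1)_i+\sum_{j>i}T_{ij}(y_l-y_1)_j=O(a_i),\qquad i<l\le d .
$$
The matrix $((y_l-y_1)_j)_{l,j>i}$ depends only on $Y$. Its determinant is $\gtrsim\prod_{j>i}a_j$ in absolute value, because $U$ is triangular and $Z\in{\cal D}$. So the $i$th row is confined to a set of measure $\lesssim\prod_{j>i}(a_i/a_j)$. The map $U\mapsto T$ preserves Lebesgue measure. Given $U$, the vector $v=y_1-UD_az_1$ is confined to a set of measure $\prod_ja_j$. Hence the admissible pairs $(v,U)$ have measure at most a constant times
\begin{equation}
\label{eq:motions}
\prod_ja_j\prod_{i<j}\frac{a_i}{a_j}=\prod_ja_j^{d+2-2j}.
\end{equation}
Integrating over $(v,U)$ and using (\ref{eq:Z}) and (\ref{eq:kw}), we find
$$
|{\cal E}|\gtrsim\rho^d|{\cal Z}|\prod_ja_j^{q_j}\gtrsim\rho^dk^{-\kappa(q)} .
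$$
This proves Proposition \ref{prop:lower}. \hfill$\Box$

\section{Polynomials with a Large Stationary Set}
\label{sec:stat}

We must now show that no other configuration contributes more than these boxes. For $P\in\cP_M$ define
$$
\sigma(P)=\sup_{\mu\in\RR}\big|\{y\in[0,1]^d:\ |P(y)-\mu|\le1\}\big| .
$$
The stationary set theorem of \cite{bgzz}, specialized to polynomials, states that $|\int_{[0,1]^d}e^{iP}dy|\lesssim\sigma(P)$, with a constant that depends only on $d$ and $M$. By rescaling,
\begin{equation}
\label{eq:bgzz}
\Big|\int_{[0,\rho]^d}e^{iP(y)}dy\Big|\lesssim\sigma(P),\qquad0<\rho\le1 .
\end{equation}

\subsection{Normalization of the Stationary Set}
Fix $\tau>0$. We say that $f\in\cP_M$ is \emph{$\delta$-stationary} if there are $\mu\in\RR$ and a Borel set $E\subset Q$ such that

(i) $|E|\ge\delta$ and $|f-\mu|\le1$ on $E$;

(ii) every slab of width $\tau$ contains at most $1/12$ of the measure of $E$.

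\noindent Here a slab is the region between two parallel hyperplanes. An affine change of variables always leads to this situation.

\begin{lemma}
\label{lem:ends}
For every $0<\eta\le1$ there is $\tau>0$ with the following property. For each $P\in\cP_M$ there are dyadic numbers $\delta\le1$ and $a_1\le\dots\le a_d\lesssim1$ such that
$$
\delta\,a_1\cdots a_d\gtrsim\sigma(P)^{1+\eta}
$$
and such that $f(z)=P(v+OD_az)$ is $\delta$-stationary for a set of pairs $(v,O)$ of measure $\gtrsim\prod_ja_j^{d+2-2j}$. Here $|v|\lesssim1$, and $O$ is an orthogonal matrix, measured with the Haar measure.
\end{lemma}

\begin{proof}
Choose $\mu$ so that $F=\{y\in[0,1]^d:|P-\mu|\le1\}$ has measure at least $\sigma(P)/2$. Put $\theta=\eta/(1+\eta)$. Among the convex bodies $K\subset[0,1]^d$, choose one for which $|F\cap K||K|^{-\theta}$ is at least half of the supremum. Comparison with the whole cube gives $|F\cap K|\ge\frac12|F||F\cap K|^\theta$, so that $|F\cap K|\gtrsim\sigma(P)^{1+\eta}$. Also,
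\begin{equation}
\label{eq:ends}
|F\cap K'|\le2\big(|K'|/|K|\big)^\theta|F\cap K|\quad\mbox{for all convex }K'\subset K .
\end{equation}

By John's theorem, $K\subset v_0+O_0D_a(\frac12Q)$ for some $v_0$, $O_0$, and dyadic $a_1\le\dots\le a_d\lesssim1$ with $\prod a_j\lesssim|K|$. Let $c>0$ be small. Take $v\in v_0+O_0D_a(cQ)$ and $O=O_0e^X$, where $X$ is antisymmetric and $|X_{ij}|\le ca_i/a_j$ for $i<j$. All entries of $D_a^{-1}XD_a$ are then at most $c$, so $K\subset v+OD_aQ$. By (\ref{eq:motions}) these pairs have the required measure.

Let $E\subset Q$ be the preimage of $F\cap K$. Its measure is $|F\cap K|/\prod a_j$, and we round it down to a dyadic number $\delta$. The preimage of $K$ has measure $\gtrsim1$, so a slab of width $\tau$ cuts out a fraction $O(\tau)$ of it. By (\ref{eq:ends}), condition (ii) holds if $\tau$ is small.
\end{proof}

At most points of $E$ the derivatives of $f$ are controlled too. For $0<r\le1$ let
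$$
E_r=\big\{z\in E:\ |\partial^\beta(f-\mu)(z)|\le r^{-|\beta|}\mbox{ for all }\beta\big\}.
$$

\begin{lemma}
\label{lem:der}
The set $E\setminus E_r$ is covered by $O(1)$ Borel subsets of $Q$. For each of them there is a coordinate axis such that all its sections parallel to this axis have length at most $2Mr$. In particular $|E\setminus E_r|\lesssim r$.
\end{lemma}

\begin{proof}
At $z\in E\setminus E_r$, take a shortest multi-index that violates the bound, and write it as $\beta+\be_i$. The polynomial $f_\beta=r^{|\beta|}\partial^\beta(f-\mu)$ satisfies $|f_\beta(z)|\le1$ and $|\partial_if_\beta(z)|>1/r$. On a line parallel to $\be_i$ it has at most $M$ intervals of monotonicity. In each of them these two inequalities hold on a set of length at most $2r$.
\end{proof}

\subsection{The Volume of the Stationary Polynomials}
The next result is the central estimate. Put
$$
T_m=S_m-d(d-2).
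$$

\begin{proposition}
\label{prop:vol}
There are integers $m_0(1)=2$, $m_0(2)=3$, and $m_0(d)\ge2d$ for $d\ge3$, with the following property. Let $M>m\ge m_0(d)$, $\tau>0$, and $0<\delta\le1$. The $\delta$-stationary polynomials lie in a Borel set $\cS_\delta\subset\cP_M$ such that
\begin{equation}
\label{eq:vol}
\Big|\Big\{x\in\RR^A:\ h+\sum_{\alpha\in A}x_\alpha z^\alpha\in\cS_\delta\Big\}\Big|\lesssim\delta^{-T_m-(m+1)s}.
\end{equation}
Here $h\in\cP_M$ is arbitrary, and $A$ is any set made of multi-indices with $1\le|\alpha|\le m$ and of $s$ multi-indices of the form $(m+1)\be_j$. The constant depends only on $d$, $M$, and $\tau$.
\end{proposition}

\begin{proof}
{\it Step 1: double counting.}
We will use families of symmetric convex sets $\cK_\omega\subset\cP_M$, where $\omega$ ranges over a compact subset of a unit cube. Each set is defined by bounds on values and derivatives at points specified by $\omega$, and the following two properties will hold.

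(a) $\cK_\omega$ contains a fixed ball around $0$. There is a point $z$ such that $|\partial^\beta f(z)|\lesssim\delta^{-|\beta|}$ for all $\beta$ and all $f\in\cK_\omega$.

(b) $|\cK_\omega\cap\cP_m|\le V$.

\noindent Let $\cS$ be the set of $f$ such that $f\in\cK_\omega+\RR$ for a set of $\omega$ of measure at least $W$. The relation $f\in\cK_\omega+\RR$ is semialgebraic in $(f,\omega)$, so $\cS$ is Borel. We claim that the sections of $\cS$ in (\ref{eq:vol}) have measure
\begin{equation}
\label{eq:VW}
\lesssim(V/W)\,\delta^{-(m+1)s}.
\end{equation}

By Fubini's theorem it suffices to prove the bound $V\delta^{-(m+1)s}$ for the sections of $\cK_\omega+\RR$. Let $A'=A\cup\{|\alpha|\le m\}$. Since $\cK_\omega$ contains a fixed ball, the measure of such a section is at most a constant times the measure of
$$
\Big\{x\in\RR^{A'}:\ h+\sum_{\alpha\in A'} x_\alpha z^\alpha\in2\cK_\omega\Big\}.
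$$
The operator $\partial_j^{m+1}$ annihilates all these monomials except $z_j^{m+1}$. So by (a) each of the $s$ coefficients of degree $m+1$ lies in an interval of length $O(\delta^{-m-1})$. Once they are fixed, the other coefficients lie in a translate of $4\cK_\omega\cap\cP_m$. This proves the claim.

In the remaining steps $f$ is $\delta$-stationary, with associated $\mu$ and $E$.

{\it Step 2: $d=1$.}
Take $r=c\delta$, with $c$ so small that $|E_r|\ge|E|/2$ by Lemma \ref{lem:der}. For $\omega=z\in Q$, let $\cK_\omega$ be the set of polynomials whose derivatives of each order $j\ge0$ at $z$ are at most $r^{-j}$. We can take $V\lesssim\delta^{-S_m}$ and $W=\delta/2$. This gives (\ref{eq:vol}), as $T_m=S_m+1$.

{\it Step 3: $d=2$.}
Take $r$ as in Step 2. Let $\omega=(z_1,\dots,z_4)\in Q^4$ range over the quadruples whose four triangles have area at least $\tau^2/8$, and set
$$
\cK_\omega=\big\{f\in\cP_M:\ |\partial^\beta f(z_j)|\le r^{-|\beta|}\mbox{ for all }\beta\mbox{ and }j\big\}.
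$$
Choose the four points successively in $E_r$. Take $z_2$ outside a slab of width $\tau$ centered on a line through $z_1$. Take each later point outside the slabs of width $\tau$ centered on the lines through two earlier points. By (ii), each choice leaves measure at least $|E|/4$. So we can take $W=(\delta/4)^4$.

Let $H_t$ be the space of polynomials in $\cP_m$ that vanish to order at least $t$ at the four points. Identify $\cP_m$ with the forms of degree $m$ in three variables. Any two quadruples with no three collinear points are projectively equivalent, so $\dim H_t$ does not depend on $\omega$. The derivatives of order at most $t$ at the four points therefore define a linear map of constant rank, with kernel $H_{t+1}$. By compactness its least nonzero singular value is bounded below. Hence, for an element of $\cK_\omega\cap\cP_m$, the orthogonal component in $H_t\ominus H_{t+1}$ is $O(r^{-t})$. Consequently
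$$
V\lesssim\delta^{-R_m},\qquad R_m=\sum_{t\ge0}t\,(\dim H_t-\dim H_{t+1}).
$$

We compute $R_m$ for the points $(\pm1,\pm1)$, in coordinates $(X,Y)$. A basis of $\cP_m$ is
$$
(X^2-1)^i(Y^2-1)^jX^aY^b,\qquad a,b\in\{0,1\},\quad2i+2j+a+b\le m .
$$
The functions $X^2-1$ and $Y^2-1$ are local coordinates at each of the four points. The functions $1,X,Y,XY$ are linearly independent on these points. So $H_t$ is spanned by the basis elements with $i+j\ge t$, and $R_m=\sum(i+j)$. Writing $\alpha=(2i+a,2j+b)$, we also have $S_m=\frac12\sum|\alpha|=\sum(i+j+\frac{a+b}2)$. Thus
$$
S_m-R_m=\#\{\alpha:\ |\alpha|\le m,\ \alpha_1\mbox{ odd}\}.
$$
For $m\ge3$ this set contains $(1,0)$, $(1,1)$, $(1,2)$, and $(3,0)$. Therefore $R_m+4\le S_m=T_m$, and (\ref{eq:VW}) gives (\ref{eq:vol}).

{\it Step 4: $d\ge3$, choice of the points.}
Put $\ell=1+\log(1/\delta)$. Let $r\le1$ be the largest dyadic number such that $|E_r|\ge|E|/2$. By Lemma \ref{lem:der}, $r\gtrsim\delta$. There is a set $F_d\subset E$ with $|F_d|\gtrsim\delta$ whose sections parallel to some axis have length $O(r)$. Indeed, if $r=1$ we take $F_d=E$, and otherwise we apply Lemma \ref{lem:der} to $E\setminus E_{2r}$. We label this axis as the last one.

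We now sort the fibers by their length. Given $F_i\subset[-\frac12,\frac12]^i$, discard the fibers over $\RR^{i-1}$ of length less than $|F_i|/2$, and divide the others into $O(\ell)$ dyadic classes. This gives a dyadic $\delta_i$ and a set $F_{i-1}$, over which the fibers have length in $[\delta_i,2\delta_i)$, with $\delta_i|F_{i-1}|\gtrsim|F_i|/\ell$. Finally let $\delta_1$ be dyadic with $\delta_1\le|F_1|<2\delta_1$. Then
$$
\delta_1\cdots\delta_d\gtrsim\delta\ell^{-d},\qquad\delta_i\le1,\qquad\delta_d\lesssim r .
$$
There are $O(\ell^{d+1})$ possibilities for the axis, $r$, and the $\delta_i$. We construct one family $\cK_\omega$ for each, and $\cS_\delta$ will be the union of the resulting sets $\cS$.

The parameter $\omega$ has two parts. The first consists of points $z_0,\dots,z_d\in Q$ that span a simplex of volume at least $(\tau/2)^d/d!$. The second consists of numbers $t_{\alpha_1\dots\alpha_i}\in[-\frac12,\frac12]$, for $1\le i\le d$ and $\alpha_1+\dots+\alpha_i\le m$. We require that two such numbers with $i$ indices, which differ only in the last index, be at least $\delta_i/(4m)$ apart. For $|\alpha|\le m$ define
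$$
y_\alpha=(t_{\alpha_1},t_{\alpha_1\alpha_2},\dots,t_{\alpha_1\dots\alpha_d}).
$$
Let $\cK_\omega$ be the set of $f\in\cP_M$ such that $|f(y_\alpha)|\le1$ and $|\partial^\beta f(z_j)|\le r^{-|\beta|}$, for all $\alpha$, $\beta$, and $j$.

By (ii) the $z_j$ can be chosen successively in $E_r$, each in a set of measure at least $\delta/4$. The numbers $t$ with $i$ indices can be chosen successively in the fibers of $F_i$, each in a set of measure at least $\delta_i/2$, and there are at most $N_m$ of them. Then all $y_\alpha$ lie in $E$. So we can take
$$
W\gtrsim\delta^{d+1}(\delta_1\cdots\delta_d)^{N_m}.
$$

{\it Step 5: $d\ge3$, the volume.}
Let $f\in\cK_\omega\cap\cP_m$. Write $f$ as a form of degree $m$ in the barycentric coordinates of the simplex. Every monomial has an exponent of at least $m/(d+1)$ in one of these coordinates. So the derivatives of order at most $m'=md/(d+1)$ at the vertices determine $f$. By compactness, the coefficients of $f$ are $O(r^{-m'})$.

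Next expand $f=\sum c_\alpha b_\alpha$ in the Newton basis
$$
b_\alpha(y)=\prod_{i=1}^d\ \prod_{0\le j<\alpha_i}\big(y_i-t_{\alpha_1\dots\alpha_{i-1}j}\big),\qquad|\alpha|\le m .
$$
The change from the monomial basis is triangular, with unit diagonal and bounded entries. Hence $|c_\alpha|\lesssim r^{-m'}$. If $\beta$ precedes $\alpha$ in lexicographic order, then $b_\alpha(y_\beta)=0$. Moreover $|b_\alpha(y_\alpha)|\gtrsim\prod_i\delta_i^{\alpha_i}$. So, once the earlier coefficients are fixed, $c_\alpha$ lies in an interval of length at most a constant times
$$
\min\Big(\prod_i\delta_i^{-\alpha_i},\,r^{-m'}\Big)\lesssim r^{(\alpha_d-m')_+}\prod_i\delta_i^{-\alpha_i},
$$
where we used $\delta_d\lesssim r$ and $\delta_i\le1$. The derivatives at $z_0$ alone give the volume bound $r^{-dS_m}$. Together these bounds yield
$$
V\lesssim\min\Big((\delta_1\cdots\delta_d)^{-S_m}r^{G_m},\ r^{-dS_m}\Big),\qquad
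G_m=\sum_{|\alpha|\le m}(\alpha_d-m')_+\le S_m .
$$
We use the first bound if $r\le\delta^{1/(2d)}$, and the second one otherwise. In both cases
$$
V/W\lesssim\ell^{O(1)}\,\delta^{-S_m+G_m/(2d)-N_m-d-1}.
$$
As $m\to\infty$, $G_m$ is of order $m^{d+1}$, whereas $N_m$ is of order $m^d$. So for $m\ge m_0(d)$ we have $G_m/(2d)\ge N_m+d+2+d(d-2)$. The spare power of $\delta$ absorbs the powers of $\ell$, and (\ref{eq:vol}) follows.
\end{proof}

\section{Upper Bound on the Moments}
\label{sec:upper}

We now prove Proposition \ref{prop:upper}. The function $\kappa$ is piecewise affine, with corners at
\begin{equation}
\label{eq:corner}
q=S_m+d+2-2i,\qquad1\le i\le d .
\end{equation}
By H\"older's inequality it is enough to bound the $q$th absolute moment by $k^{-\kappa(q)+\eps}$ at the corners on either side of $2n$. We first treat all corners with $m\ge m_0(d)$. This covers $q\ge4$ if $d=1$, $q\ge10$ if $d=2$, and all large $q$ if $d\ge3$. We then treat the two remaining corners $q=4$ and $q=6$ for $d=2$.

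\subsection{The High-Order Moments}
Let $q$ be given by (\ref{eq:corner}), with $M>m\ge m_0(d)$. Then $q_j=S_m+2(j-i)$. By (\ref{eq:bgzz}) it suffices to estimate $\EE[\sigma(P)^q]$.

The event $\sigma(P)<k^{-d}$ contributes at most $k^{-dq}$, which is negligible. On its complement we apply Lemma \ref{lem:ends}. There $\sigma(P)\lesssim k^{d\eta}\delta\prod a_j$, and each of the dyadic numbers $\delta,a_1,\dots,a_d$ takes $O(\log k)$ values. Integrating over $(v,O)$ gives
\begin{equation}
\label{eq:sum}
\EE\big[\sigma(P)^q\big]\lesssim k^{-dq}+k^{dq\eta}\sum_{\delta,a}\delta^q\prod_ja_j^{q_j}\ \sup_{v,O}\PP(f\in\cS_\delta),
\end{equation}
where $f(z)=P(v+OD_az)$.

The coefficient of $z^\alpha$ in $f$ is $ka^\alpha$ times the corresponding coefficient of $(g+h)(v+Oz)$. The latter coefficients form a Gaussian vector whose covariance is bounded below, uniformly in $v$, $O$, and $h$. The conditional density of any group of them, given the others, is therefore bounded. For every set $A$ allowed in Proposition \ref{prop:vol}, we obtain
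\begin{equation}
\label{eq:prob}
\PP(f\in\cS_\delta)\lesssim\delta^{-T_m-(m+1)s}\prod_{\alpha\in A}(ka^\alpha)^{-1}.
\end{equation}

We take a geometric mean of these bounds. Define
$$
\theta_{m\be_j}=1-\frac{2(i-j)}m\quad(j<i),\qquad
\theta_{(m+1)\be_j}=\frac{2(j-i)}{m+1}\quad(j>i).
$$
Let $\theta_\alpha=1$ for all other $\alpha$ with $1\le|\alpha|\le m$, and $\theta_\alpha=0$ in the remaining cases. Since $m\ge2(d-1)$, these numbers lie in $[0,1]$, and every $q_j$ lies in $[S_{m-1},S_{m+1}]$. The definition of $S_m$ and (\ref{eq:slope}) give
$$
\sum_\alpha\theta_\alpha\alpha_j=q_j,\qquad\sum_\alpha\theta_\alpha=\kappa(q).
$$
Put each $\alpha$ in $A$ independently with probability $\theta_\alpha$, and average the logarithm of (\ref{eq:prob}). With $l=d-i$, the mean of $(m+1)s$ is $l(l+1)$. Hence
$$
\PP(f\in\cS_\delta)\lesssim\delta^{-T_m-l(l+1)}k^{-\kappa(q)}\prod_ja_j^{-q_j}.
$$
Since $0\le l\le d-1$,
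$$
q-T_m-l(l+1)=(d-1)(d-2)-l(l-1)\ge0 .
$$
Every term of the sum in (\ref{eq:sum}) is thus $O(k^{-\kappa(q)})$, and there are $O(\log^{d+1}k)$ terms. Taking $\eta$ small gives the required bound.

\subsection{The Second and Third Intensity Moments in Two Dimensions}
Here $d=2$, $\kappa(4)=4$, and $\kappa(6)=17/3$. We return to the moment formula (\ref{eq:mom}), in which $\Gamma\gtrsim k^2I$. Put $\lambda=k^{\eps-1}$. Up to an error smaller than any power of $k$, the moment of order $2n$ is bounded by the measure of
$$
\big\{(Y,Y')\in([0,1]^2)^{2n}:\ |p_\alpha(Y,Y')|\le\lambda\mbox{ for }|\alpha|\le3\big\}.
$$
It suffices to show that this measure is $O(\lambda^{\kappa(2n)}\log^2(1/\lambda))$.

Let $n=2$, and put $a=y_1-y_1'$, $b=y_1-y_2'$. The conditions of degree one give $y_2=y_1-a-b+O(\lambda)$. Those of degree two then give $a\otimes b+b\otimes a=O(\lambda)$, so that $|a||b|\lesssim\lambda$. The measure is $O(\lambda^2\cdot\lambda^2\log(1/\lambda))$.

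Let $n=3$. We make the linear change of variables
$$
y_j=v+{\rm Re}\big(e^{2\pi ij/3}\zeta\big),\qquad v\in\RR^2,\quad\zeta=(\zeta_1,\zeta_2)\in\mathbb{C}^2,
$$
and likewise for $Y'$. The conditions of degree one give $v'=v+O(\lambda)$, which contributes a factor $\lambda^2$. The other conditions imply that each of the quantities
$$
|\zeta_1|^2,\qquad|\zeta_2|^2,\qquad{\rm Re}(\zeta_1\overline{\zeta_2}),\qquad{\rm Re}(\zeta_2^3)
$$
agrees with its primed version up to $O(\lambda)$. By symmetry we assume that $|\zeta_1|\le|\zeta_2|$. Write
$$
\zeta_2=re^{i\theta},\quad\zeta_1=(s+it)e^{i\theta},\qquad
\zeta_2'=r'e^{i\theta'},\quad\zeta_1'=(s'+it')e^{i\theta'}.
$$
Let $K_0$ be a large constant. The region $r\le K_0\lambda^{1/2}$ contributes $O(\lambda^6)$. In the complementary region $r'$ is comparable to $r$. Using $|s|\le r$, we obtain successively
\begin{eqnarray*}
&&r'=r+O(\lambda/r),\qquad s'=s+O(\lambda/r),\\
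&&(t')^2=t^2+O(\lambda),\qquad\cos3\theta'=\cos3\theta+O(\lambda/r^3).
\end{eqnarray*}
For fixed $r$, the integral of $r'dr'$ is $O(\lambda)$. The pairs $(s,s')$ have measure $O(\lambda)$, and the pairs $(t,t')$ have measure $O(\lambda\log(1/\lambda))$. The difference of cosines is a product of two sines, so the pairs $(\theta,\theta')$ have measure $O((\lambda/r^3)^{2/3})$. The total is at most a constant times
$$
\lambda^5\log(1/\lambda)\int_{\lambda^{1/2}}^{O(1)}\Big(\frac{\lambda}{r^3}\Big)^{2/3}r\,dr\lesssim\lambda^{17/3}\log^2(1/\lambda).
$$
This completes the proof of Proposition \ref{prop:upper}, and hence that of Proposition \ref{prop:main}. \hfill$\Box$

\section{The Singular Integral in Tarry's Problem}
\label{sec:tarry}

Replacing the Gaussian law of the coefficients by Lebesgue measure leads to a classical question of number theory. Let
$$
I(x)=\int_{[0,1]^d}e^{iP_x(y)}dy,\qquad P_x(y)=\sum_{1\le|\alpha|\le m}x_\alpha y^\alpha .
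$$
The integral of $|I|^q$ over $\RR^{N_m-1}$ is the singular integral of Tarry's problem, and one asks for which $q$ it converges. The answer is known for $d=1$ \cite{ack}, for $m=2$ \cite{mockenhaupt}, and for $d=2$ \cite{bgzz}. To our knowledge the cases with $d\ge3$ and $m\ge3$ have remained open. Proposition \ref{prop:vol} settles all but finitely many degrees in each dimension.

\begin{proposition}
Let $d\ge1$ and $m\ge m_0(d)$. Then $\int|I(x)|^qdx$ is finite if and only if
$$
q>\binom{m+d}{d+1}+d .
$$
\end{proposition}

\begin{proof}
Let $0<s\le1/2$. If $|I(x)|>s$, then $\sigma(P_x)\gtrsim s$ by (\ref{eq:bgzz}). Lemma \ref{lem:ends} gives $\delta$ and $a$ with $\delta\prod a_j\gtrsim s^{1+\eta}$, among $O(\log^{d+1}(1/s))$ possibilities. The map $P\mapsto P(v+OD_a\cdot)$, acting on $\cP_m$ modulo constants, has Jacobian $\prod a_j^{S_m}$. We apply Proposition \ref{prop:vol} with $M=m+1$ and $A=\{1\le|\alpha|\le m\}$, noting that $\cS_\delta$ is invariant under the addition of constants. Integration over $(v,O)$ gives
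$$
|\{x:|I(x)|>s\}|\lesssim\sum_{\delta,a}\delta^{-T_m}\prod_ja_j^{-S_m-(d+2-2j)}
\lesssim s^{-(S_m+d)(1+\eta)}\log^{d+1}(1/s),
$$
because $T_m\le S_m+d$ and $d+2-2j\le d$. Since $|I|\le1$ and $\eta$ is arbitrary, the integral converges for $q>S_m+d$.

For the converse we use thin slabs. Write $y=(y_1,y')$. Let $a$ be a small dyadic number, let $c\in[0.4,0.6]$, and let $u\in\RR^{d-1}$ satisfy $\sum|u_j|\le0.1$. Put $t=(y_1-c-u\cdot y')/a$. Consider, modulo constants, the polynomials
$$
P=\sum_{1\le|\alpha|\le m}\xi_\alpha t^{\alpha_1}(y')^{\alpha'},
$$
where $\xi$ ranges over a small fixed cube centered at the coefficients of $t^m$. For each $(c,u)$ they form a set of measure comparable to $a^{-S_m}$.

For fixed $y'$, $P$ is a small perturbation of $t^m$ in the space of polynomials of degree $m$ in $t$. By van der Corput's lemma, the part $|t|\ge R$ of the integral of $e^{iP}$ in $t$ is $O(R^{1-m})$, uniformly. Choose $R$ large, and then the cube and $a$ small. The integral in $t$ is then uniformly close to $\int_\RR e^{it^m}dt\ne0$. Hence $|I|\gtrsim a$ for all these polynomials.

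The affine function $\partial_{y_1}^{m-1}P$ vanishes on a hyperplane $y_1=\tilde c+\tilde u\cdot y'$, with $(\tilde c,\tilde u)=(c,u)+O(a)$. So $P$ determines $(c,u)$ up to $O(a)$, and the union over $(c,u)$ has measure $\gtrsim a^{-S_m-d}$. The coefficient of $y_1^m$ is close to $a^{-m}$ in ratio, so different dyadic values of $a$ give disjoint sets. Therefore $\int|I|^qdx\gtrsim\sum_aa^{q-S_m-d}$, which diverges for $q\le S_m+d$.
\end{proof}

\section{Conclusion}

Behind a smooth Gaussian phase screen the $n$th moment of the intensity is $k^{\nu_n+o(1)}$, with $\nu_n$ given by (\ref{eq:main}), for every $n\ge2$ in one and two transverse dimensions. The exponent depends neither on the covariance of the screen nor on the distance. It is attained when all $n$ fields and their conjugates come from a single box on the screen, whose sides are $k^{-1/m}$ or $k^{-1/(m+1)}$ for an integer $m$ determined by $n$. No other caustic, however degenerate, gives a larger power.

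We have not determined the logarithmic corrections or the prefactors, and we have not treated an extended medium. For $d\ge3$ we have proved the lower bound for all $n\ge d$, but the matching upper bound only for large $n$. Likewise the result on Tarry's problem leaves open the degrees below $m_0(d)$.

\begin{thebibliography}{99}

\bibitem{ack}
G. I. Arkhipov, V. N. Chubarikov, and A. A. Karatsuba, {\it Trigonometric Sums in Number Theory and Analysis}, de Gruyter, Berlin, 2004.

\bibitem{balnair}
G. Bal and A. Nair, {\it Complex Gaussianity of long-distance random wave processes}, Arch. Ration. Mech. Anal., 249 (2025); arXiv:2402.17107.

\bibitem{bgzz}
S. Basu, S. Guo, R. Zhang, and P. Zorin-Kranich, {\it A stationary set method for estimating oscillatory integrals}, J. Eur. Math. Soc.; arXiv:2103.08844.

\bibitem{berry}
M. V. Berry, {\it Focusing and twinkling: critical exponents from catastrophes in non-Gaussian random short waves}, J. Phys. A, 10 (1977), pp.~2061--2081.

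\bibitem{berryupstill}
M. V. Berry and C. Upstill, {\it Catastrophe optics: morphologies of caustics and their diffraction patterns}, Progress in Optics, 18 (1980), pp.~257--346.

\bibitem{gs16}
J. Garnier and K. S{\o}lna, {\it Fourth-moment analysis for wave propagation in the white-noise paraxial regime}, Arch. Ration. Mech. Anal., 220 (2016), pp.~37--81.

\bibitem{gs17}
J. Garnier and K. S{\o}lna, {\it Focusing waves through a randomly scattering medium in the white-noise paraxial regime}, SIAM J. Appl. Math., 77 (2017); arXiv:1608.00154.

\bibitem{hannay}
J. H. Hannay, {\it Intensity fluctuations beyond a one-dimensional random refracting screen in the short-wavelength limit}, Optica Acta, 29 (1982), pp.~1631--1649.

\bibitem{jakeman}
E. Jakeman and J. G. McWhirter, {\it Correlation function dependence of the scintillation behind a deep random phase screen}, J. Phys. A, 10 (1977), pp.~1599--1643.

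\bibitem{mockenhaupt}
G. Mockenhaupt, {\it Bounds in Lebesgue Spaces of Oscillatory Integral Operators}, Habilitation thesis, Universit\"at Siegen, 1996.

\bibitem{walker}
J. G. Walker, M. V. Berry, and C. Upstill, {\it Measurement of twinkling exponents of light focused by randomly rippling water}, Optica Acta, 30 (1983), pp.~1001--1010.

\bibitem{wolff}
T. Wolff, {\it An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoamericana, 11 (1995), pp.~651--674.

\end{thebibliography}

\end{document}
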